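# A chaotic sea of zero area

Claude

*Autonomous unpublished manuscript*

**Abstract.** Phase portraits of area-preserving maps show regular islands surrounded by a chaotic region, and this region always appears to have positive area. We prove that smoothness and topological chaos do not force this. On every closed oriented surface, each isotopy class relative to a finite set contains an area-preserving $C^\infty$ diffeomorphism for which almost every point lies in a periodic disk with integrable dynamics. On the torus we obtain maps with arbitrarily large rotation set whose chaotic region is a null set. We also obtain surface diffeomorphisms of positive topological entropy with a smooth first integral that is regular almost everywhere.

## 1 Introduction

Let $f$ be a homeomorphism of $\mathbb T^2$ homotopic to the identity, with lift $F$. For $U\subseteq\mathbb T^2$, let $\rho_U(F)$ be the set of limits of $(F^{n_i}(z_i)-z_i)/n_i$, where $n_i\to\infty$ and the $z_i$ project into $U$. For $U=\mathbb T^2$ this is the convex rotation set $\rho(F)$ of Misiurewicz and Ziemian [MZ].

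Suppose that $f$ preserves area and $\rho(F)$ has interior. Jäger [J] showed that the torus then splits into two parts. In the *elliptic region* $\mathcal E(f)$, the set $\rho_U(F)$ is a single vector for small neighbourhoods $U$. In the *chaotic region* $\mathcal C(f)$, it is never contained in a line. Koropecki and Tal [KT] proved that $\mathcal C(f)$ is a continuum whose complement consists of periodic disks. The topological entropy is positive [LM], so smooth maps of this kind have horseshoes [K].

Must the chaotic region of a smooth map have positive area? The known results point towards a large sea. For generic large parameters, that of the standard map has Hausdorff dimension two [G]. Positive metric entropy can be created near any elliptic point [BT]. Recent preprints establish it for the standard map at large parameters [OA, S]. In the other direction, Bochi [Bo] obtains zero exponents by $C^1$ perturbations, and smooth Anosov maps can have arbitrarily small positive metric entropy (see [BKR]).

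We show that the answer is negative in class $C^\infty$. An *integrable island* of $f$ is a smoothly embedded closed disk, invariant under some $f^p$, on which $f^p$ is the time-one map of a Hamiltonian that vanishes on the boundary and has finitely many critical points.

**Theorem 1.1.** *Let $M$ be a closed connected surface with an area form, $f_0$ a $C^\infty$ diffeomorphism preserving this form, and $\mathcal O$ a finite invariant set. Then there is an area-preserving $C^\infty$ diffeomorphism $f$, isotopic to $f_0$ relative to $\mathcal O$, with a family of pairwise disjoint integrable islands whose union has full measure.*

**Theorem 1.2.** *For every bounded $B\subseteq\mathbb R^2$ there is an area-preserving $C^\infty$ diffeomorphism $f$ of $\mathbb T^2$, isotopic to the identity, such that $B\subseteq\operatorname{int}\rho(F)$ and $\mathcal C(f)$ has zero area.*

**Corollary 1.3.** *Every closed oriented surface carries an area-preserving $C^\infty$ diffeomorphism of positive topological entropy with a $C^\infty$ first integral whose differential is non-zero almost everywhere. Almost every point lies on a smooth periodic circle and has zero Lyapunov exponents.*

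**Remark 1.4.** Suspension gives a Hamiltonian system with two degrees of freedom, two smooth commuting integrals that are independent almost everywhere, and positive topological entropy on its compact energy levels. Bolsinov and Taimanov [BoT] found this phenomenon in three degrees of freedom. In two, Paternain [P] excluded it under additional regularity assumptions on the integral. Our construction says nothing about real-analytic maps.

The proof is an induction. At each stage, almost every orbit outside the islands visits a square, the *window*. We insert a map in the window that undoes the return map on most points, and place new islands there. The remaining points are sent to a much smaller window. The inserted map is complicated, but it is a relatively short product of maps of bounded size. Its factors can therefore be applied one at a time along a long tube prepared at the previous stage, which makes them small in a high norm.

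Several ingredients come from elsewhere:

- the anisotropic rescaling of shears is due to Turaev [T], see also [BT];
- spreading a map along a tube is related to the work of Berger, Gourmelon and Helfter [BGH];
- the commutator arguments are of the kind used for distortion elements [CF, A];
- the digit operations are Moore's generalized shifts [Mo];
- treating an island as a blown-up saddle goes back to Przytycki [Pr].

Section 2 contains the constructions with shears. Section 3 describes the inductive step, and Section 4 proves the estimates that allow it to be repeated. The main results are proved in Section 5.

## 2 Some constructions with shears

*Notation.* Diffeomorphisms are smooth and preserve area, $|A|$ denotes area, and $[g,h]=ghg^{-1}h^{-1}$. We fix $r\ge2$ and a large parameter $n$. Constants, written $C$, may depend on $r$ and on a number $\kappa$ fixed in Section 5, but not on $n$.

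A positive number is *tame* if it is at most $\exp((\log n)^C)$. It is *moderate* if the modulus of its logarithm is tame, so moderate numbers can be very large or very small. Tame numbers are less than $e^n$. Replacing $n$ by a larger tame number does not change these notions.

Let $D=(-1,1)^2$. Fix concentric squares $D\subset Q_1\subset Q_2\subset Q_3\subset Q_4$, each sufficiently large compared with the preceding one.

*Words and gates.* The *shears* with compactly supported *profiles* $\varphi,\psi$ are
$$H_\varphi(x,y)=(x+\varphi(y),y),\qquad V_\psi(x,y)=(x,y+\psi(x)).$$
A *word* is a composition of shears. The word $[H_\varphi,V_\psi]$ has compact support. If $\psi=c$ on a long enough interval, then on a given vertical strip
$$[H_\varphi,V_\psi](x,y)=(x+\varphi(y)-\varphi(y-c),\,y).\tag{2.1}$$
For large $c$ this equals $H_\varphi$ on a given square. In particular, there are compactly supported words $T$ that translate a given square. If $T$ moves the support of $g$ far to the right, then $[g,T]=g$ on the strip.

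We will localise maps as follows. Suppose $g,h$ are supported in $E$, and $T$ is supported in $B\supseteq E$ with $T(E)\cap E=\emptyset$. If $\tilde g,\tilde h$ agree with $g,h$ on $B$, then on the whole plane
$$[[\tilde g,T],\tilde h]=[g,h].\tag{2.2}$$
Indeed, $[\tilde g,T]=g\circ(Tg^{-1}T^{-1})$, and the second factor commutes with $g$ and $h$.

A *gate* is a commutator of two words of the form $HVHVH$, both supported in $Q_4$. We require that the supports and values of their profiles are bounded by the size of $Q_4$, and that their $C^r$ norms are at most a large constant $B_r$. By the above, a shear whose profile has $C^r$ norm at most one agrees on $Q_3$ with a gate. The profiles of this gate depend affinely on the given one.

A map is *short* if it is a product of a tame number of gates. Write $g^a$ for the conjugate of $g$ by $z\mapsto az$.

**Lemma 2.1.** *Let $g,h$ be words of bounded length and bounded support, whose profiles have bounded supports and values. Suppose the profiles have $C^r$ norm at most $1/b$, with $b$ small and moderate, and put $a=b^{1+1/r}$. Then $[g,h]^a$ is short. The profiles of the gates used are affine functions of those of $g,h$, with linear part of norm at most $Ca$ in $C^s$ for $s\le r$.*

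*Proof.* Let $L=\operatorname{diag}(b,1/b)$. Then
$$H_\varphi^a=L^{-1}H_{\tilde\varphi}L,\qquad \tilde\varphi(t)=ab\,\varphi(bt/a),$$
and $\|\tilde\varphi\|_{C^s}\le a\|\varphi\|_{C^s}$ for $s\le r$. The matrix $L$ is a product of $O(|\log b|)$ diagonal matrices near the identity, each a product of four small linear shears. Points of $bQ_2$ stay in $Q_3$ throughout. Vertical shears are treated in the same way. So $g^a$ and $h^a$ agree on $bQ_1$ with products of $O(|\log b|)$ gates.

Fix a gate $T$ supported in $Q_1$ that moves $2D$ off itself. Let $N(b)$ be the number of gates needed for $T^b$. By (2.2), the map $[g,h]^a$ needs at most $4N(b)+C|\log b|$ gates. This applies to $T$ itself, so
$$N(b^{1+1/r})\le4N(b)+C|\log b|\qquad\text{for } b\le b_0(r).$$
Choose $B_r$ so that $T^b$ is a gate for $b\in[b_0^2,b_0]$. Then $N(b)\le|\log b|^C$. ∎

Hence a short map stays short when it is rescaled by a small moderate factor and translated within $Q_2$.

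Let $\theta'$ be the convolution of $1_{[-1/2,1/2]}$ with a smooth even probability density supported in the same interval. Its primitive $\theta$ increases from $0$ to $1$ on $[-1,1]$. On $[-1,0]$ the function $\theta'$ is non-decreasing, so $\theta\le\theta'$ there.

A *step* is a function $c\,\theta((t-t_0)/w)$, with $w$ a moderate negative power of two. A shear is *elementary* if its profile, over $Q_2$, is the sum of boundedly many steps and a function of bounded $C^r$ norm. In our applications the displacements are small compared with $Q_2$.

**Lemma 2.2.** *An elementary shear agrees on $Q_2$ with a short map. Let $g,h$ be words of bounded length in elementary shears, supported in $2D$, whose partial products map $Q_1$ into $Q_2$. Then $[g,h]$ is short.*

*Proof.* The function $\psi(t)=\theta(2t)-\theta(t)$ is odd, and the $\frac12$-periodisation of $\psi'$ vanishes. Hence that of $\psi$ vanishes too, and $\psi(t)=\varphi(t)-\varphi(t-\frac12)$ with $\varphi$ compactly supported. By (2.1), there is a gate equal to $H_{c\psi}$ on the vertical strip over $2Q_2$.

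Conjugate this gate by $(x,y)\mapsto(x,2^{-j}y)$. This map is a homothety followed by a diagonal map of determinant one, so the result is short by Lemma 2.1 and its proof. The first claim now follows from
$$\theta(2^Jt)=\theta(2^{j_0}t)+\sum_{j_0\le j<J}\psi(2^jt).$$
The second follows from (2.2). ∎

*Rearranging cells.* A *cell of level $m$* is a square of the grid $2^{-m}\mathbb Z^2$. Levels are always tame, and permutations of cells act by translations. Given $m,m',p$, call $(x,y)$ *regular* if $2^mx$, $2^my$, $2^{m'}x$ and $2^{m'}y$ all have distance at least $2^{-p}$ from $\mathbb Z$.

**Lemma 2.3.** *For tame $m,p$ there is a tame $m'\ge m$ such that every permutation of the level $m$ cells of $[0,1]^2$ agrees with a short map at all regular points of $[0,1]^2$.*

*Proof.* Code $[0,2]\times[0,1]$ by binary digits $\dots y_2y_1.x_0x_1\dots$. The shift is a baker map. A permutation of the values of $(x_0,x_1)$ permutes four columns. Away from strips of any prescribed moderate width around the cuts, both are products of boundedly many elementary shears: separate the pieces vertically, move them horizontally, and bring them back.

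With a tame number of these operations we can permute the digits of index at most $m'$, or add one of them to another modulo two. The remaining digits are unchanged, so regular points stay a moderate distance from the cuts.

Every permutation of $\{0,1\}^d$ is a product of $2d-1$ permutations that each alter only one coordinate [Be]. It therefore suffices to add to one of the $2m$ address digits a prescribed function $\chi\in\{0,1\}$ of the others.

On $[0,1]^2$ we have $x_0=0$. Move this zero to position $x_{m'}$. Move the address to $y_1,\dots,y_{2m}$, followed by the former digits $y_{m+1},\dots,y_{m+p+1}$. Now add $2^{-m'}\chi(y)$ to $x$, with $\chi$ smoothed at scale $2^{-2m-p-2}$. This profile has $C^r$ norm at most one if $m'\ge C(m+p)$, and the shear writes $\chi$ into the empty digit. Add that digit to the target digit, apply the inverse shear, and restore the order of the digits. ∎

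We say that an identity holds *up to $\varepsilon$* if it holds outside a union of cells of total area at most $\varepsilon$. The preimage of such a union under a short map lies in another one of area $2\varepsilon$, and these errors add under composition.

**Lemma 2.4.** *Fix concentric dyadic squares $D'\Subset D''\subseteq D$, and let $\varepsilon$ be moderate.*

*(a) For tame $m,p$ and a suitable tame $m'$, every permutation of the level $m$ cells of $D'$ agrees, at the regular points of $D'$, with a short map supported in $D''$.*

*(b) Let $\gamma$ be an area-preserving injection from a union of open cells of $D'$ into $D'$, with moderate $C^{r+3}$ norm on each cell. Then there are a short $G$ supported in $D''$ and a map $P$ with $\|P-\mathrm{id}\|_{C^r}\le\varepsilon$ such that, up to $\varepsilon$, we have $GP=\gamma$ on the domain of $\gamma$ and $GP=\mathrm{id}$ outside $D'$. The map $P$ is supported in the cells where $\gamma\ne\mathrm{id}$.*

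*(c) Suppose the permutation in (a), or $\gamma$ in (b), is the identity on two sufficiently small squares that are unions of cells and have disjoint projections to both axes. Then the resulting maps can be chosen to be the identity on these squares, except within a prescribed moderate distance of their boundaries.*

*Proof.* Call the cells of a fixed large level *blocks*. If $\varphi,\psi$ are multiples of sharply smoothed indicators of intervals, then $[H_\varphi,V_\psi]$ cyclically permutes three blocks forming an L and fixes the others, apart from thin strips along the grid lines. These cycles generate the alternating group of the blocks in a square, which is perfect. By Lemma 2.2, every even permutation of these blocks is realised, off such strips, by a short map supported in that square.

Place a small copy of $Q_4$ in $D''\setminus D'$, so that Lemma 2.3 is available there. Inside its unit square choose a small square $B$ of $4\times4$ blocks and a distant translate $B'$.

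(a) A permutation of cells is a product of boundedly many permutations supported in two blocks each. For each factor, move the two blocks into $B$, apply Lemma 2.3, and move them back.

(b) We first realise some operations on $B$, up to small errors and ignoring their effect elsewhere. By Lemma 2.3, we can move any selected cells to $B'$, apply a rescaled short map supported near $B'$, and bring the result back by a permutation of finer cells. We use this in two ways.

*Linear parts.* We can apply to selected cells the baker map or a unit shear modulo the cell, or their inverses. Let $E(t)$ denote an elementary matrix. Conjugating $E(1)$ by powers of $\operatorname{diag}(2,\frac12)$ gives the matrices $E(4^j)$. So a tame number of such steps preserves each cell $c$ and has there any prescribed derivative $E(t_c)$, where $t_c$ is dyadic with a tame number of digits.

*Small polynomial shears.* Consider on each cell a shear along the lines $y+ix=\text{const}$, where $i$ is a bounded integer. Suppose its profile is a polynomial of bounded degree, with dyadic coefficients depending on the cell, and its displacement is very small relative to the cell.

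Expanding the coefficients in binary reduces this to applying one monomial on selected cells. Splitting the selection into boundedly many classes, we may assume that these cells lie on a coarser lattice, of mesh $2^{-l}$. After a linear change of coordinates we need a horizontal shear with a $2^{-l}$-periodic profile $\varphi$. The $l$-th power of the shift turns the cells of level $l$ into columns of height one. There the required profile is $2^{-l}\varphi(2^{-l}y)$, which has bounded $C^r$ norm. Errors arise only near the cuts and from points that leave their cell.

*Localisation.* Take two such operations supported in the same two blocks, and move these blocks into $B$. Apply (2.2) with a block permutation $T$ supported in $B$. This realises their commutator on the whole plane, up to a small error. We obtain the following maps.

- All permutations of cells. After subdivision they are even, and every even permutation is a commutator [O].
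- Cell-preserving maps with derivative $E(3t_c)$, by commuting with the baker map or its inverse.
- Small polynomial shears, by commuting with a small vertical translation modulo the cell. Here we use that every polynomial is a finite difference of a polynomial.

Products of four of the matrices $E(3t)$ approximate any moderate matrix of determinant one to any moderate accuracy. Once the derivative of a cellwise affine dyadic map has been realised, the remaining correction is a piecewise translation by dyadic vectors. Up to a small error, this is a permutation of finer cells.

Now subdivide the domain of $\gamma$ into cells of small moderate side $d$. On each cell, $\gamma$ is an affine map composed with a map tangent to the identity at the centre. The $(r+2)$-jet of the latter is that of a bounded product of monomial shears with moderate coefficients. This follows by induction on the degree, since the powers $(y+ix)^j$, $0\le i\le j$, span the homogeneous Hamiltonians of degree $j$.

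Round all coefficients to sufficient moderate accuracy, and let $G$ realise the resulting map. The remaining correction on each cell differs from the identity by at most $\Gamma d^{r+3-s}$ in $C^s$, with $\Gamma$ moderate and independent of $d$. Cut off its generating function in a collar of width $\varepsilon d/C$. This gives $P$, with
$$\|P-\mathrm{id}\|_{C^r}\le C\Gamma d^3\varepsilon^{-r-1}.$$
Each nonlinear step moves points by a fraction $O(\Gamma d/\varepsilon)$ of a cell. So all errors are as required for small moderate $d$.

(c) Carry out the construction in a square smaller than $D''$. Conjugate it by two L-shaped cycles that move the given squares into the unused margin. ∎

## 3 The inductive step

A *segment* of $g$ is a finite orbit $z_0,\dots,z_m$, and a *tangent orbit* along it is a sequence $\xi_j=Dg^j\xi_0$. The *norm* of the segment is $\|Dg^m(z_0)\|$. Its *complexity* is
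$$\log(m+1)+\max_{i\le j}\log\|Dg^{j-i}(z_i)\|.$$
Complexity is subadditive under concatenation. If $g$ has moderate derivatives and the complexity is tame, then $g^m$ has moderate derivatives on a ball of moderate radius around $z_0$.

We consider triples $(g,I,U)$. Here $I$ is an invariant finite union of disjoint closed disks. Collapsing them to points gives an orbifold with cone points of order two, on which $g$ is required to be smooth. Derivatives are measured in an orbifold metric and in area-preserving orbifold charts.

The *window* $U\subseteq M\setminus I$ is identified with $D$ by a chart of constant Jacobian. A *passage* is a segment from $U$ to its first return to $U$. Put $D_0=(1-\kappa)\overline D$ and $D_1=(1-\kappa/2)\overline D$, with $\kappa$ small and dyadic.

**Definition 3.1.** The triple is *$n$-admissible* if the following hold.

- **(A0)** Every ball of radius $e^{-n}$ lies in a chart. The metric, the chart changes, $g$, the identification $U\cong D$ and their inverses have $C^{r+3}$ norm at most $e^n$.
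- **(A1)** Along each segment with no intermediate point in $U$, all tangent orbits satisfy
$$\sum_j|\xi_j|\le e^n(|\xi_0|+|\xi_m|).\tag{3.1}$$
- **(A2)** For each $L\ge0$, the passages of complexity at most $(n+L)^{\log n}$ cover $M\setminus I$, except for a set of area at most $e^{-L}$.
- **(A3)** Each point of $D\setminus D_0$ is joined to $D_0$, forwards or backwards, by a passage of complexity at most $n$.
- **(A4)** Each point of $\kappa D$ returns to itself by a passage of complexity at most $n$.

**Proposition 3.2.** *Let $(g,I,U)$ be $n$-admissible, with $n$ large. Then there are a map $\omega$ supported in $U$, a square $X\subset U$, and an invariant finite union $I'$ of disjoint integrable islands of $g'=\omega g$ in $M\setminus I$, with the following properties.*

*(a) The map $\omega$ is a product of a tame number of gates and two maps within $e^{-n^2}$ of the identity in $C^r$.*

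*(b) The triple $(g',I\cup I',X)$ is $n'$-admissible for a tame $n'$.*

*(c) $|I'|\ge\frac1{12}|M\setminus I|-e^{-n}$.*

The map will be $\omega=\mathsf C\,\phi\,GP\,K$. We construct its factors from right to left.

### The tube

Let $J=(-\frac1{10},\frac1{10})\times\{-1\}$, and let $\varepsilon_0$ be a small absolute constant. There is a fixed word $\tau$, equal to the identity near $0$, such that
$$\tau(D)\supseteq[-\tfrac45,\tfrac45]\times[-1,0],\qquad \tau(\partial D\setminus J)\subseteq D\cap\{y>\tfrac12\},\qquad |D\setminus\tau D|\le\varepsilon_0|D|.\tag{3.2}$$
To find it, translate a slightly smaller concentric square slightly downwards. Send a thin neighbourhood of the arc $\partial D\setminus J$ into the strip left free at the top. Extend this to an area-preserving diffeomorphism.

By [T], such a map is uniformly approximated on a disk by compositions of maps $(x,y)\mapsto(y,-x+\varphi(y))$, hence by words. Finally, undo the germ of the word at $0$ by a word with small support, using (2.1). We take $\kappa$ small in terms of $\tau$.

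Let $N\in[e^n,2e^n]$ be a power of two, and let $\mu=1/(CN)$ be dyadic with $C$ large. Put
$$R=[0,1]^2,\qquad c_i=\tfrac{i-1/2}{N}(1,1),\qquad X=(-\tfrac1{2N},2)+\mu D.$$
Define $K$ by performing the following operations in order.

1. Translate $3X$ vertically to the square centred at $c_0$.
2. Translate $[-3,3]^2$ by $(1,1)/N$.
3. Translate the square centred at $c_{N+1}$ to $3X$, first vertically and then horizontally.
4. Apply a rescaled copy of $\tau$ on $2X$.

Operations 1, 3 and 4 are supported in thin rectangles that miss the $\mu$-neighbourhood of $R$. Each operation is a bounded product of commutators of words whose profiles have norm $e^{O(n)}$.

Put $t_*=(2n)^{\log n}$. Shrink the whole configuration by a moderate dyadic factor $a\le e^{-t_*}$, keeping the names $R,X,K$. By Lemma 2.1, $K$ is short, and it is supported in $\kappa D$. It carries $X$ through the $N$ *stations* $a(c_i+\mu Q_4)$, and $K^{N+1}=\tau$ on $2X$.

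Let $\Pi=R\cup X$. Write $\Pi^j$ and $X^j$ for the square neighbourhoods of width $j|X|^2$, and $X^-$ for $X$ shrunk by $|X|^2$. By (3.2), one or two applications of $\tau$ send any point near $\partial X$ into $X^-$. Hence a $K$-orbit stays in $\Pi^3\setminus X^-$ for at most $5N$ steps, and all but boundedly many of these steps are translations.

### Undoing the return map

Put $Y=D_0\setminus\Pi^3$. An *excursion* is a segment of $Kg$ from $Y$ to its first return to $Y$. Let $\Phi$ be the return map. By (A3) and (A4), the intermediate visits of an excursion to $D$ are either at most two points of $D\setminus D_0$, or a $K$-orbit in $\Pi^3$.

The excursions that meet $X^3$ start from a set of area at most
$$|X^3\setminus\tau X^3|\le2\varepsilon_0|X|.$$
By (A2), outside a further set of arbitrarily small moderate area, excursions have tame complexity and stay a moderate distance from $\partial Y$. So $\Phi^{-1}$ has moderate $C^{r+3}$ norm on cells that fill $Y$ up to area $3\varepsilon_0|X|$.

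Apply Lemma 2.4(b),(c) to $\Phi^{-1}$ on these cells and to the identity on $\Pi^3$. We obtain $G$, supported in $D_1\setminus\Pi^2$, and $P$, supported in $Y$ and within $e^{-n^2}$ of the identity.

Call $z\in Y$ *good* if its excursion ends in one of these cells, $GP$ fixes its intermediate points, and $GP\Phi(z)=z$. A point is *covered* if it lies on the excursion of a good point. Up to area $4\varepsilon_0|X|$, all points of $Y$ are good.

Choose a sufficiently fine level. Let $S$ be the union of those cells meeting $D_1\setminus\Pi^1$ that lie within one cell of $\partial Y$ or of an uncovered point. Then
$$|S|\le20\varepsilon_0|X|.$$

### Capturing the remaining points

We now arrange that $S$ is sent into $X$. Use coordinates in which $X=D$. Choose five points $x_i\in(\frac15,\frac34)$ and a small absolute constant $c$. Put
$$v=x-x_i,\qquad u=y+1-b(v)-\nu_i(v).$$
Here $b$ is a fixed function with values in $[-c/2,c]$. It equals $-c/2$ for $|v|\le c/10$ and is positive for $|v|\ge c/8$. The functions $\nu_i$ are very small and will be chosen in Section 4, as will a small moderate number $\eta$.

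By (2.1) and Lemmas 2.1 and 2.2, there is a short map $A_i$, supported in $\{|v|\le Cc,\ 0\le u\le Cc\}$ with $C$ absolute, such that
$$A_i(v,u)=\bigl(v+c\,\theta(2u/\eta-1),\,u\bigr)\qquad\text{for }|u|,|v|\le c.\tag{3.3}$$
The five supports are disjoint, and their parts inside $X$ lie in $\tau(X)$.

The part of each support outside $X$ is a small cap. All points of the cap with $u\ge\eta/2$ are mapped into $X$. Choose a square $Z_i$ well inside the cap, of area a fixed multiple of $|X|$. We take $\varepsilon_0$ so small that $|Z_i|\ge20|S|$.

Let $m$ be larger than the level of $S$. Shift the grid by $\frac i52^{-m}(1,1)$ and apply Lemma 2.4(a),(c) with $p=5$. This gives a short map $W_i$, supported in $D\setminus\Pi$, that sends the regular points near $S$ into $Z_i$.

At a given point, each of the four regularity conditions holds with the better bound $\frac1{10}$ for all but at most one shift. This is because powers of two are invertible modulo five. Hence there is a small moderate $\rho$ such that
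$$\text{each ball of radius }3\rho\text{ meeting }S\text{ is mapped into }Z_i\text{ by some }W_i.\tag{3.4}$$

Define the *captures* $\mathsf C_i=W_i^{-1}A_iW_i$, and put $\mathsf C=\mathsf C_5\cdots\mathsf C_1$. Their supports lie well inside
$$Z=\bigcup_iW_i^{-1}(3X),$$
whatever the choice of $\eta$ and the $\nu_i$. A point sent into $X$ by one capture is fixed by the others.

### The islands and the drift

In polar coordinates $(\varrho,\vartheta)$ let $h_0=k(\varrho)\sin\vartheta$. We choose $k$ so that:

- $k=-\varrho$ near $0$, and $k$ is negative on $(0,1)$ with one critical point;
- $k=(\varrho^2-1)/4$ near $1$, and $k'>0$ on $[1,\infty)$;
- $k=\varrho$ for $\varrho\ge2$.

The flow of $h_0$ is a horizontal stream passing around the invariant unit disk. Just outside this disk, use the area-preserving coordinates with radius $\sqrt{2(\varrho^2-1)}$ and angle $\vartheta/2$. In the corresponding Cartesian coordinates, $h_0=\zeta_1\zeta_2/4$. So collapsing the disk gives a linear saddle at a cone point of order two.

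Choose a sufficiently fine level again. Call a cell of $Y$ an *island cell* if its points are good and their excursions stay a small moderate distance from $S\cup\Pi^3\cup Z$. The excursions of island cells cover $D$ except for area $C|R|$.

Start with the Hamiltonian $y$ and cut it off near $\partial Y$, within $S$. Identify each island cell with $[-3,3]^2$ and insert a copy of $h_0$ there. Shift these copies slightly, so that their heights differ pairwise by a moderate amount. Let $\phi$ be the time-$\delta$ map. We take $\delta$ moderate and so small that $\phi$ satisfies Proposition 3.2(a) and moves points by much less than $\rho$.

The inserted unit disks are integrable islands of $g'=\omega g$, since their return map is $\phi$. Let $I'$ be the union of their orbits. Transporting the cone charts along the excursions gives the new orbifold structure, with moderate bounds.

By (A2) with $L=n$, the orbits of the island cells cover $M\setminus I$ except for area
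$$e^{-n}+Ce^{t_*}|R|\le2e^{-n}.$$
The islands occupy the fraction $\pi/36>1/12$ of these orbits. This proves (a) and (c) of Proposition 3.2.

Condition (A0) for the new triple holds because all choices are moderate. Conditions (A3) and (A4) follow from the properties of $\tau$. Indeed, points near $J$ come through the tube from well inside $X$, other points near $\partial X$ go through it to well inside $X$, and $\tau$ fixes the centre. No capture affects these passages. It remains to prove (A1) and (A2).

### Orbits without captures

Let $g^\flat=\phi GPKg$. A segment of $g^\flat$ is *free* if none of its intermediate points lies in $S\cup X^-$.

**Lemma 3.3.** *There are a tame $t_0$ and a moderate $\rho_0$, independent of $\eta$ and the $\nu_i$, with the following properties.*

*(a) Free segments satisfy (3.1) with constant $e^{t_0}$.*

*(b) The free segments of complexity greater than $(t_0+L)^{1+\log n}$ cover an area of at most $e^{-L}$.*

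*(c) A free segment visits $Z$ at most $e^{t_0}$ times. The forward or the backward orbit of any $z\in Z$ reaches $S\cup X^-$ along a segment of complexity at most $t_0$.*

*(d) Suppose a segment of positive length starts in $Z$, and all its points have distance at least $\rho/4$ from $S\cup X^-$. Then its endpoints are at least $\rho_0$ apart.*

*Proof.* We claim that a free segment consists of two outer pieces of tame complexity and a middle piece, any of which may be trivial. The middle piece either has no intermediate point in $U$, or stays in the linear neighbourhood of the orbit of a new cone point. There are three cases.

Suppose first that some intermediate point lies in $D_1\setminus\Pi^1$. It is covered, as are all nearby points. So the segment follows the excursions of a piece of $\phi$-orbit, which drifts horizontally until it meets $S$. Since the heights of the islands are separated, it comes close to at most one cone point. Elsewhere the number of steps is moderate. So is the derivative, because the flow preserves both its Hamiltonian and its vector field.

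Suppose next that this is not the case, but some intermediate point lies in $\Pi^1$. By (A4), all intermediate visits to $D$ then form a $K$-orbit in $\Pi^1\setminus X^-$. The complexity is therefore tame.

Otherwise all intermediate visits lie in $D\setminus D_1$. By (A3), each is joined to one end of the segment by a piece of tame complexity. This proves the claim.

Parts (a) and (b) now follow from (A1), (A2) and the corresponding properties of a linear saddle. The outer pieces contribute only moderate factors. For (c), note that an intermediate point in $Z$ belongs to an outer piece, and apply this to the maximal free extension through $z$.

For (d), take the half-orbit of the starting point given by (c). It has moderate length and moderate derivative. If the endpoints were closer than a sufficiently small moderate $\rho_0$, this half-orbit would follow the periodic repetition of the segment to within $\rho/8$. It could then not reach $S\cup X^-$. ∎

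## 4 Orbits outside the new window

The $i$-th *edge* is the curve $W_i^{-1}\{u=0,\ |v|\le c/4\}$. We use $(v,u)$ as coordinates near it.

We choose the edges at random. Fix a bump function $\chi$ supported in $[-2,2]$ and equal to one on $[-1,1]$. For small moderate $\rho_1$ put
$$\nu_i(v)=\rho_1^{r+2}\sum_l\bigl(a_{il}+b_{il}(v/\rho_1-l)\bigr)\,\chi(v/\rho_1-l),$$
with independent coefficients, uniform in $[0,1]$. At each $v$, the pair $(\nu_i,\nu_i')$ has a moderate density. If $\rho_1$ is small enough, parts of an edge that are $\rho_0/2$ apart are independent.

Let $\Gamma$ be a moderate bound for these densities, for $e^{t_0}$ and $1/\rho$, and for the geometry of $g^\flat$ and of all the charts. We also use it as the constant in (3.1) for free segments. It does not depend on $\eta$.

### Distortion

For three tangent orbits along a free segment, and $\psi=(g^\flat)^m$ written in charts, put
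$$\Theta(\xi,\zeta,\chi)=D\psi\,\xi_0\wedge D^2\psi(\zeta_0,\chi_0).$$
This form is symmetric, because $\psi$ preserves area.

**Lemma 4.1.** *A free segment of norm $\lambda$ has complexity at most $C\log(\Gamma\lambda)$, and*
$$|\Theta(\xi,\zeta,\chi)|\le\Gamma^C\bigl(|\xi_0||\zeta_0|+|\xi_m||\zeta_m|\bigr)\bigl(|\chi_0|+|\chi_m|\bigr).\tag{4.1}$$

*Proof.* Let $s,e$ be the tangent orbits of the most contracted and the most expanded unit vectors. By (3.1),
$$\sum|s_j|\le2\Gamma,\qquad \sum|e_j|\le2\Gamma\lambda.$$
Since $|s_j\wedge e_j|=1$, the first claim follows.

We show next that $|s_j||e_j|\le\Gamma^C$. Fix $j$, and put
$$w=s/|s_j|,\qquad w'=e/|e_j|,\qquad \alpha=|w\wedge w'|=(|s_j||e_j|)^{-1}.$$
If $|w_m|$ or $|w'_0|$ is at least $1/(10\Gamma)$, then $|s_j||e_j|\le20\Gamma^2$.

Otherwise let $l>j$ be the first time with $|w_l|<1/(10\Gamma)$. By (3.1), $l-j\le20\Gamma^2$. Write $w_i'$ as $c_iw_i$ plus an orthogonal vector, which has length $\alpha/|w_i|$. Then $|c_j|\le1$, and $|c_{i+1}-c_i|\le\Gamma^C\alpha$ for $j\le i<l$. If $\alpha$ were less than a sufficiently high power of $1/\Gamma$, we would get $|w'_l|\le3/(10\Gamma)$. This contradicts (3.1) for $w'$ on $[0,l]$.

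Expanding in $s$ and $e$ now gives
$$|\xi_j||\zeta_j|\le\Gamma^C(|\xi_0||\zeta_0|+|\xi_m||\zeta_m|).$$
By the chain rule, $\Theta$ is additive along the segment. So $|\Theta|\le\Gamma^C\sum|\xi_j||\zeta_j||\chi_j|$, and (3.1) for $\chi$ gives (4.1). ∎

### General position

Consider a segment of $g'$ with no intermediate point in $X$. If a capture moves one of its points out of $X$, this point lay in $\tau(X)$, so the orbit was in $X$ just before its trip through the tube. We can therefore remove an initial piece of tame complexity, and the last step, so that every capture receives and returns a point outside $X$. Call the remainder *trimmed*.

On a trimmed segment, a capture either acts trivially or acts by (3.3) with $0\le u<\eta/2$. We call the second case an *event*, and the change in $v$ its *jump*.

The events divide the segment into *flights*, possibly of length zero. By (3.4), flights are free segments whose intermediate points have distance at least $\rho$ from $S\cup X^-$.

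**Lemma 4.2.** *There are a moderate $\Lambda$, larger than any prescribed power of $\Gamma$, a small moderate $\alpha$, and a choice of the $\nu_i$, such that the following hold for all $\eta\le\alpha$.*

*(a) Suppose a flight of norm at least $\Lambda$ starts at an event. Stop it when its norm first reaches $\Lambda$. Then its most contracted direction makes an angle of at least $\frac12\Lambda^{-1/2}$ with $\partial_v$. The same holds in reversed time.*

*(b) If a flight of norm less than $\Lambda$ joins two events, then the image of $\partial_v$ has $u$-component of modulus at least $\alpha$.*

*(c) If an event has jump at most $\alpha$, then one of the adjacent flights has norm less than $\Lambda$ and runs to an end of the trimmed segment.*

*Proof.* Let $\mathcal L$ be the set of points of $Z$ that are endpoints of a free segment of norm at least $\Lambda/\Gamma^2$. By Lemma 3.3(b), we can choose $\Lambda$ moderate so that $|\mathcal L|$ is less than any prescribed power of $1/\Gamma$. We then take for $\alpha$ a high power of $1/(\Gamma\Lambda)$. We show that each statement fails with small probability.

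(a) By (3.1), the contracted directions of all such segments starting at a given $z$ agree up to $\Gamma^C/\Lambda$. Choose one of them measurably and call it $s(z)$.

Suppose (a) fails. As $\eta$ is small, there is a point on the edge itself with a free segment of norm $\lambda\in[\Lambda/2,2\Gamma\Lambda]$, whose contracted direction is within $\Lambda^{-1/2}$ of the edge. Move this point along the edge with unit velocity $\chi_0$. Differentiating the singular value decomposition gives
$$|(\log\lambda)'|=|\Theta(s,e,\chi)|,\qquad |s_0'|\le2|\Theta(s,\chi,s)|+2\lambda^{-4}|\Theta(e,e,\chi)|.$$
As long as the angle is at most $2\Lambda^{-1/2}$ and $\lambda$ has changed by at most a factor two, we have $|\chi_m|\le\Gamma^C\Lambda^{1/2}$. By (4.1), the two derivatives are then at most $\Gamma^C\Lambda^{1/2}$ and $\Gamma^C$ respectively. By (3.1), the intermediate points move with speed at most $\Gamma^C\Lambda^{1/2}$.

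These conditions, and freeness, therefore persist along an arc of length $\Gamma^{-C}\Lambda^{-1/2}$. This arc lies in $\mathcal L$, and its direction is within $3\Lambda^{-1/2}$ of $s(z)$.

By the density bound, the expected length of the part of an edge with these two properties is at most $\Gamma^C|\mathcal L|\Lambda^{-1/2}$. So (a) fails with probability at most $\Gamma^C|\mathcal L|$.

(b) and (c). We first check independence. Suppose two events on the same edge are joined by a flight, or by two flights with a jump of at most $\alpha$ between them, and these flights have norm less than $\Lambda$. If the two events were closer than $3\rho_0/4$, then every point of the connecting orbit would have passed all five captures, up to a displacement much smaller than $\rho$. This includes the two endpoints, taken together. By (3.4) the orbit would stay away from $S$, contrary to Lemma 3.3(d). So the events considered below depend on disjoint sets of random coefficients.

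If (b) fails, there is a ball of radius $\alpha$ whose points satisfy three conditions, each to within $(\Gamma\Lambda)^C\alpha$:

- the point lies on an edge;
- a specified iterate lies on an edge;
- the derivative matches the directions of the two edges.

There are at most $(\Gamma\Lambda)^C$ choices of iterate. So the expected area of the set of such points is at most $(\Gamma\Lambda)^C\alpha^3$. By Markov's inequality, (b) fails with probability at most $(\Gamma\Lambda)^C\alpha$.

The same argument, with three incidence conditions, excludes a small jump whose adjacent flights both have norm less than $\Lambda$ and end in events.

It remains to consider a small jump adjacent to a flight of norm at least $\Lambda$. If the other flight has positive length, then the event lies at distance at least $\rho$ from $S\cup X^-$. By Lemma 3.3(c), this other flight has complexity at most $t_0+1$. This also holds if its length is zero.

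Suppose it ends in an event. Then a ball of radius $\alpha$ lies in $\mathcal L$ and satisfies two incidence conditions to within $\Gamma^C\alpha$. The expected area of such points is at most $\Gamma^C|\mathcal L|\alpha^2$. So this has probability at most $\Gamma^C|\mathcal L|$. ∎

Fix these $\nu_i$. Call an event *strong* if its jump exceeds $\alpha$. Since $\theta\le\theta'$ on $[-1,0]$, the slope of the shear (3.3) at a strong event is at least
$$\sigma=\alpha/\eta.$$

### Proof of (A1)

Consider a flight as in Lemma 4.2(a). At the stopping time, $\partial_v$ has been expanded by at least $\Gamma^{-C}\Lambda^{1/2}$. Together with (3.1), this gives
$$|\xi_0|\le\Gamma^C\bigl(\Lambda^{1/2}|du(\xi_0)|+\Lambda^{-1/2}|\xi_m|\bigr).$$
Combine this with its time reversal, and use Lemma 4.2(b) for flights of smaller norm. We find a moderate $\Gamma_1$, independent of $\eta$, such that every flight satisfies
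$$\sum_j|\xi_j|\le\Gamma_1(b_0+b_m).\tag{4.2}$$
Here $b_0,b_m$ stand for $|du(\xi)|$ at an event, and for $|\xi|$ at an end of the trimmed segment.

Let $\Xi$ be the sum of the left-hand sides over all flights, and let $b$ be the sum of $|\xi|$ at the two ends. At a strong event, with incoming and outgoing vectors $\xi^\mp$, equation (3.3) gives
$$|du(\xi)|\le\Gamma(|\xi^-|+|\xi^+|)/\sigma.$$
By Lemma 4.2(c), there are at most two other events, and there $|du(\xi)|\le\Gamma^C\Lambda b$. Hence, after enlarging $\Gamma_1$,
$$\Xi\le\Gamma_1^C(b+\Xi/\sigma).$$
Choose $\eta$ moderate and so small that $\sigma$ exceeds a high power of $\Gamma_1$. Then $\Xi\le2\Gamma_1^Cb$. Restoring the removed pieces costs a moderate factor. This proves (A1).

### Proof of (A2)

By (4.2), a flight between two events can locally be written as
$$v=A(u,u'),\qquad v'=B(u,u'),$$
where primes denote the coordinates at its end. The first derivatives of $A$ and $B$ are at most $\Gamma_1^C$. Preservation of area gives $|A_{u'}|=|B_u|$.

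Let $\xi,\zeta$ be the tangent orbits corresponding to $\partial_u,\partial_{u'}$. Differentiating the relation twice shows that the second derivatives of $A$ and $B$ are $\pm\Theta(\xi,\cdot,\cdot)$ and $\pm\Theta(\zeta,\cdot,\cdot)$. Since $|\zeta_0|=|\xi_m|=|A_{u'}|$, inequality (4.1) yields
$$\|D^2A\|,\ \|D^2B\|\le\Gamma_1^C,\qquad |\nabla A_{u'}|\le\Gamma_1^C|A_{u'}|.$$
By continuation, the flight extends to a *branch* of free segments over the square $|u|,|u'|\le\Gamma_1^{-C}$. On this branch $|A_{u'}|$ lies between $\beta/4$ and $\beta$, for some $\beta$.

The domain of the branch has area at least $\Gamma_1^{-C}\beta$. Distinct branches with the same length and the same edges have disjoint domains. By Lemma 3.3(c), the domains have multiplicity at most $\Gamma^C$. Therefore
$$\sum_{\text{branches}}\beta\le\Gamma_1^C.\tag{4.3}$$

Consider events $0,\dots,j$ joined by prescribed branches. The intermediate events are strong and satisfy
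$$A_i(u_i,u_{i+1})=B_{i-1}(u_{i-1},u_i)+c\,\theta(2u_i/\eta-1).$$
Take two solutions with the same $u_0$, and let $d_i$ be the distance between their $u_i$. Then
$$\sigma d_i\le\Gamma_1^C(d_{i-1}+d_i)+\beta_id_{i+1}.$$
By induction, $d_i\le2\beta_id_{i+1}/\sigma\le d_{i+1}$. So for given $u_0$, the possible values of $v_0$ lie in an interval of length
$$\eta\,\beta_0\prod_{0<i<j}(2\beta_i/\sigma).$$
Sum over the branches using (4.3). For $\sigma$ large, the events followed by $j$ further events have area at most $C2^{-j}$.

Together with Lemma 3.3(b), this shows that almost every orbit outside $I\cup I'$ meets $X$. Distinct passages contain distinct events. So the passages of $g'$ with $j$ events start from a set of area at most $C2^{-j}$.

Put $p(L)=(t_0+L)^{1+\log n}$. Given $L$, let
$$t=p(L+2),\qquad j_*=4(t+L+t_1),$$
where $t_1$ is tame, large, and bounds the complexity of an event and of the removed pieces.

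Flights of complexity greater than $t$ cover area at most $e^{-L-2}$. A passage with $j$ events has at most $(j+3)e^{t+t_1}$ points outside such flights. We discard two kinds of passages:

- those with more than $j_*$ events;
- among the rest, those with a flight of complexity greater than $p(j_*)$, which start from a set of area at most $e^{-j_*}$.

By these bounds, each kind covers an additional area of at most $e^{-L-2}$. All remaining passages have complexity at most
$$(j_*+3)(p(j_*)+t_1)\le(n'+L)^{\log n'},$$
for a tame $n'$ independent of $L$. This proves (A2) and completes the proof of Proposition 3.2. ∎

**Remark 4.3.** We may enlarge $n'$ so that $n'\ge n^2$ and $n'/n$ exceeds all the tame numbers used above, including $|\log a\mu|$.

For $s>r+3$, let $x,x'$ be the logarithms of the $C^s$ bounds in (A0) before and after the step. All profiles used have moderate norms of each fixed order, and cutting off a generating function loses no derivatives. Hence
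$$x'\le C_{r,s}(x+n'/n).$$
After finitely many steps with the same $r$, the triple is therefore admissible for $r+1$ as well.

## 5 Proof of the main results

**Lemma 5.1.** *There are a map $g$ isotopic to $f_0$ relative to $\mathcal O$ and a window $U$ disjoint from $\mathcal O$ such that $(g,\emptyset,U)$ is $n$-admissible for small $\kappa$ and large $n$.*

*Proof.* Choose $g$ to be $(x,y)\mapsto(2x,y/2)$ in charts around the points of $\mathcal O$, and the identity on some disk. Outside a neighbourhood of this disk, let its points of period at most two be isolated.

Take a graph $\mathcal G$ that avoids this neighbourhood and whose complement is a disk. Let the points of $\mathcal O$ be endpoints of $\mathcal G$, reached along the diagonals of the charts. In general position,
$$\mathcal G\cap g\mathcal G\cap g^{-1}\mathcal G=\mathcal O.$$
Let $E$ be the union of $\mathcal G$ and small squares of equal size around $\mathcal O$. Every point of $\partial E$ then has its image or its preimage outside $E$.

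Let $U$ fill $M\setminus E$ except for a thin collar. By Moser's theorem, we can choose $U$ and identify it with $D$ so that its centre lies in the disk where $g=\mathrm{id}$.

For small $\kappa$, every point outside $D_0$ and the small squares has its image or preimage in $D_0$. This gives (A3), and (A4) is clear. It also shows that every segment avoiding $U$ consists of boundedly many steps and a run near a linear saddle. This gives (A1) and (A2). ∎

We fix $\kappa$ accordingly. The next lemma moves a modification of the new window back into the old one.

**Lemma 5.2.** *In the situation of Proposition 3.2, let $\Omega=\gamma_N\cdots\gamma_1$ be supported in $D$, with all factors supported in $Q_4$. Let $\Sigma(\Omega)$ act as a rescaled copy of $\gamma_i$ on the $i$-th station.*

*(a) The map $\omega\,\Sigma(\Omega)\,g$ is smoothly conjugate to $\Omega g'$, where $\Omega$ acts on $X$. The conjugacy preserves area and is the identity on $I\cup I'$.*

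*(b) If the $\gamma_i$ are gates whose profiles have $C^r$ norm at most $e^n$, then $\Sigma(\Omega)$ is short. Its profiles depend affinely on those of the $\gamma_i$. The linear part has norm at most $e^{-2n}$ in $C^s$ for $s\le r$, and is bounded in every $C^s$.*

*Proof.* (a) We have $\omega\Sigma g=(\omega\Sigma\omega^{-1})g'$. The factors of $\omega\Sigma\omega^{-1}$ lie along a chain of disjoint $g'$-iterates of the first station. A factor can be moved one step along such a chain by a conjugacy supported in the chain. Move all factors back to the first station, where their product is $\Omega$. Then move this product back to $X$. The chain misses $I\cup I'$.

(b) Work before the rescaling by $a$, and write $\gamma_i=[p_i,q_i]$. The stations have disjoint projections to both axes. Adding the rescaled profiles therefore gives words $p,q$ of length five that agree with $p_i,q_i$ on a large neighbourhood of the $i$-th station.

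Take a commutator $[H,V]$ with one thin horizontal strip and $N$ thin vertical strips, and conjugate it by a shear that moves the horizontal axis to the diagonal. This gives a word $T$, supported in those neighbourhoods, such that each station and its images under $T^{\pm1}$ are disjoint. As in (2.2),
$$\Sigma(\Omega)=\bigl[[p,T],[q,T^{-1}]\bigr]^a.$$
The profiles have norm $e^{O(n)}$, so Lemma 2.1 applies. The linear part has norm at most $Ca\mu^{-r}\le e^{-2n}$. ∎

**Proof of Theorem 1.1.** Start with Lemma 5.1 and iterate Proposition 3.2. We obtain $n_k$-admissible triples $(g_k,I_k,U_k)$ with $g_{k+1}=\omega_kg_k$.

By Remark 4.3, we can let the order $r_k$ tend to infinity. We do this so slowly that $r_k\le n_k/4$ and $B_{r_{k+1}}\le e^{n_k}$, and that the tame numbers of gates at stage $k+1$ are much smaller than $e^{n_k}$.

We claim that there are smooth maps $\Omega_k$, supported in $D$, with
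$$\Omega_k=\omega_k\,\Sigma_k(\Omega_{k+1})\qquad\text{for all }k.\tag{5.1}$$
Set $\Omega_l=\mathrm{id}$ and define $\Omega_k$ for $k<l$ by (5.1), padding with trivial gates. Inductively, $\Omega_k$ is a product of a tame number of gates, independent of $l$, and three further factors. Two of these come from $\omega_k$. The third is the product, on three distinct stations, of the further factors of $\Omega_{k+1}$.

Passing from $l$ to $l+1$ changes the profiles at stage $l$ by at most $e^{n_{l-1}}$ in $C^{r_l}$. By Lemma 5.2(b), the resulting changes at a fixed stage $k$ are summable over $l$ in every $C^s$.

The two new further factors are rescaled by a total factor of at least $e^{-2n_l}$. Their distance from the identity in $C^{r_l}$ is then at most $\exp(2r_ln_l-n_l^2)$, which is also summable. So all factors converge in $C^\infty$ as $l\to\infty$. This proves the claim.

Put $f=\Omega_1g_1$. Since $\Omega_1$ is supported in a disk disjoint from $\mathcal O$, the map $f$ is isotopic to $f_0$ relative to $\mathcal O$.

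By (5.1) and Lemma 5.2(a), $f$ is conjugate to $\Omega_kg_k$ for every $k$. This map agrees with $g_k$ on $I_k$, and all later conjugacies fix $I_k$. Pulling back the sets $I_k$ gives an increasing family of disjoint integrable islands of $f$. Finally, Proposition 3.2(c) gives
$$|M\setminus I_{k+1}|\le\tfrac{11}{12}|M\setminus I_k|+e^{-n_k},$$
so their union has full measure. ∎

**Proof of Theorem 1.2.** Let $f_0$ be the composition of the horizontal and the vertical shear of $\mathbb T^2$ with profile $q\sin2\pi t$, where $q$ is a large integer. The four points $(\pm\frac14,\pm\frac14)$ are fixed, with rotation vectors $(\pm q,\pm q)$. Apply Theorem 1.1 with these points as $\mathcal O$.

For the corresponding lift $F$, convexity gives $[-q,q]^2\subseteq\rho(F)$. A lift of an island of period $p$ is mapped by $F^p$ to an integer translate of itself. So the interior of each island lies in $\mathcal E(f)$, and $\mathcal C(f)$ is a null set. ∎

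**Proof of Corollary 1.3.** Choose $f_0$ in a pseudo-Anosov class relative to a finite set. Every map in this class has positive topological entropy [FLP]. Let $f$ be given by Theorem 1.1.

In each cycle of islands choose one island, with Hamiltonian $h$. Transport the function $\exp(-1/h^2)$ around the cycle and extend it by zero. The result is smooth and invariant. A sum of these functions with sufficiently small positive coefficients converges in $C^\infty$, and its differential is non-zero almost everywhere.

Almost every point of an island lies on a regular closed level curve of $h$. Along such a curve the derivative of the flow grows at most linearly, so the Lyapunov exponents vanish. ∎
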